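# Isomorphism Testing for Sparse Graphs Excluding an Induced Subdivision

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every graph $F$ and every integer $t$, isomorphism can be decided in polynomial time on graphs with no $K_{t,t}$ subgraph and no induced subdivision of $F$. This strictly extends the theorem of Grohe and Marx on excluded topological subgraphs. It settles the isomorphism problem for $K_{t,t}$-free $H$-graphs when $H$ ranges over an arbitrary class: the problem is polynomial if the class excludes a minor, and GI-complete otherwise. In particular, $K_{t,t}$-free string graphs are tractable. We also obtain a dichotomy for all $K_{t,t}$-free classes defined by finitely many forbidden induced subgraphs. No representation has to be given. The algorithm combines an isomorphism-invariant decomposition, whose separators may be arbitrarily large, with computation in permutation groups.

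## 1 Introduction

An *isomorphism* between graphs $G_1$ and $G_2$ is a bijection of their vertex sets preserving adjacency and non-adjacency. We write $G_1\simeq G_2$ if one exists. No polynomial-time test for $G_1\simeq G_2$ is known. Babai [5] gave a quasipolynomial one, and a recent preprint [15] improves the time to $n^{O(\log n)}$. A graph class is *GI-complete* if the general problem reduces in polynomial time to its restriction to that class.

For sparse graphs, polynomial algorithms have been found for increasingly general classes. Luks [19] treated bounded degree and Ponomarenko [27] treated excluded minors. Grohe and Marx [13] unified the two results by treating every class that excludes a topological subgraph. Later work improved the dependence on the excluded graph [14, 17, 23]. For classes defined by finitely many forbidden subgraphs, a complete dichotomy is known [24]. Much less is known when the forbidden patterns are *induced*. There is a classification for one forbidden induced minor [6], and a nearly complete one for two forbidden induced subgraphs [8, 28].

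Induced patterns are the relevant ones for intersection graphs. An *$H$-graph* [7] is the intersection graph of connected subgraphs of a subdivision of a *host* graph $H$. An *$\mathcal H$-graph* is an $H$-graph for some $H$ in a class $\mathcal H$. Trees as hosts give the chordal graphs, and planar hosts give the *string graphs*, the intersection graphs of curves in the plane.

For a single tree $T$, isomorphism of $T$-graphs is fixed-parameter tractable in $|T|$, as shown by Ağaoğlu Çağırıcı and Hliněný [1] and by Arvind, Nedela, Ponomarenko and Zeman [3]. The problem becomes GI-complete for a host with two cycles [2], and also when the host ranges over all trees [18]. These hardness proofs use graphs with large complete bipartite subgraphs. We show that this is unavoidable for every class of hosts that excludes a minor.

**New contribution.** Call a graph *$K_{t,t}$-free* if it has no $K_{t,t}$ subgraph, induced or not. We prove that isomorphism is polynomial on $K_{t,t}$-free graphs with no induced subdivision of a fixed graph $F$ (Theorem 4.1). Neither hypothesis can be dropped, since both chordal graphs and subdivided graphs are GI-complete.

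The theorem contains the results of [13, 19, 27]. It also covers $K_{t,t}$-free string graphs, and disk graphs and even-hole-free graphs of bounded clique number. To our knowledge, these cases were not known. Two dichotomies follow, one for $\mathcal H$-graphs and one for hereditary classes (Corollaries 4.2 and 4.3).

An example of Pohoata [26] and Davies [10] shows what is new. Take vertices $x_1,\dots,x_p$ and $q$ disjoint paths on $p$ vertices each, and join $x_i$ to the $i$-th vertex of every path. The result is a $K_{2,2}$-free string graph, yet it contains a subdivision of $K_p$ once $q\ge\binom p2$. The paths are interchangeable, and each has $p$ neighbors. Thus we cannot decompose along small separators, as is done in [13, 14, 23].

Informally, we proceed as follows. The *closure* of a vertex consists of the vertices that it determines up to repeated choices among boundedly many options. This notion comes from Grohe, Neuen and Wiebking [14] and Neuen [22, 23]. We prove that sorting the vertices by the sizes of their closures yields a tree-like decomposition (Section 2). Its separators can be large, but one vertex below a separator splits it into color classes of bounded size. That suffices for classical group-theoretic tools (Section 3), including the tower-of-groups idea [4] that underlies [1], to assemble the isomorphisms bottom-up (Section 4).

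The proofs of statements marked **(\*)** are in the Appendix.

## 2 Structure and decomposition of sparse graphs

**Sparse graphs.** A subdivision is *proper* if every edge receives at least one new vertex. In the *$j$-subdivision*, every edge receives exactly $j$. Let $\mathcal S(h,t)$ be the class of $K_{t,t}$-free graphs with no induced proper subdivision of $K_h$. A proper subdivision of $K_h$ contains an induced subdivision of every graph on at most $h$ vertices, so it suffices to study these classes. We fix $h\ge4$ and $t$. A *constant* is a number depending only on $h$ and $t$.

Two vertex sets *touch* if they intersect or are joined by an edge. The set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$. An $X$–$Y$ path meets $X$ only in its first vertex and $Y$ only in its last. We use three known results.

**Theorem 2.1 (Dvořák [11]).** *The class $\mathcal S(h,t)$ has bounded expansion. In particular, there is a constant $\delta\ge1$ such that, for every $G\in\mathcal S(h,t)$:*

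- *$G$ has an orientation with all out-degrees at most $\delta$;*
- *every graph $F$ whose $1$-subdivision is a subgraph of $G$ has at most $\delta|V(F)|$ edges.*

**Theorem 2.2 (Gartland, Korhonen and Lokshtanov [12]; Hendrey, Norin, Steiner and Turcotte [16]).** *For every $\Delta$ there is $\beta$ such that a graph of maximum degree at most $\Delta$ with $s$ disjoint $X$–$Y$ paths has at least $s/\beta$ pairwise non-touching $X$–$Y$ paths.*

**Theorem 2.3 (Mader [20]).** *There is a constant $\mu$ such that every graph of average degree at least $\mu$ contains a subdivision of $K_h$.*

For the rest of this section, let $G\in\mathcal S(h,t)$ have vertex set $V$ and $n$ vertices. Fix an orientation as in Theorem 2.1; it is used only in proofs.

**Colors and closures.** A coloring $\chi$ of $V\times V$ is *coherent* if $\chi(u,v)$ determines the following:

- whether $u=v$, and whether $uv$ is an edge;
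- the color $\chi(v,u)$;
- for all colors $c,c'$, the number of $w$ with $\chi(u,w)=c$ and $\chi(w,v)=c'$.

The Weisfeiler–Leman algorithm finds the coarsest coherent refinement of a coloring in polynomial time. A *color class* is a maximal set of vertices $v$ with the same $\chi(v,v)$.

We use standard consequences of coherence [9]. The color $\chi(u,v)$ determines the color classes of $u$ and $v$. It determines the number of $u$–$v$ walks that visit prescribed color classes in a prescribed order. It also determines the *valency*
$$\operatorname{val}(u,v)=|\{v':\chi(u,v')=\chi(u,v)\}|.$$

For $D\subseteq V$, let $\pi_D$ be the coarsest partition of $V$ into *cells* that refines the color classes, makes every vertex of $D$ a singleton, and is *stable*. Stability means that, for every cell $A$ and color $c$, the number $|\{w\in A:\chi(v,w)=c\}|$ depends only on the cell of $v$. In particular, the edges between two cells form a biregular graph.

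Let $\tau\ge2\delta$ be a threshold, to be fixed later. We call $D$ *closed* if every cell of $\pi_D$ outside $D$ has more than $\tau$ vertices.

**Procedure 2.4.** We compute a coloring $\chi$ and the *closure* $\operatorname{cl}(v)$ of each vertex $v$.

1. Let $\chi$ be the coarsest coherent coloring.
2. For each $v$, start with $D=\{v\}$. While $D$ is not closed, add to it all cells of $\pi_D$ with at most $\tau$ vertices. Call the result $\operatorname{cl}(v)$.
3. If $\chi(u,v)$ always determines whether $v\in\operatorname{cl}(u)$, stop. Otherwise split the colors according to this relation, pass to the coarsest coherent refinement, and return to Step 2.

There are at most $n^2$ rounds, so the procedure takes polynomial time. Every automorphism of $G$ preserves $\chi$ and $\operatorname{cl}$. From now on, both denote the final output.

**Lemma 2.5.** *Let $D$ be closed.*

*a) If $v\in D$, then $\operatorname{cl}(v)\subseteq D$.*

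*b) If $u\in D$ and $v\notin D$, then $\operatorname{val}(u,v)>\tau$.*

*c) If $W,W'$ are color classes with $|W|\ge|W'|$, then each vertex of $W$ has at most $2\delta$ neighbors in $W'$.*

*d) If $v\notin D$ and $Q$ is a color class, then $v$ has at most $2\delta$ neighbors in $D\cap Q$.*

*Proof.* a) For $D'\subseteq D$, the partition $\pi_D$ refines $\pi_{D'}$. Hence every cell of $\pi_{D'}$ of size at most $\tau$ lies in $D$, and Step 2 never leaves $D$.

b) The color $\chi(u,\cdot)$ is constant on the cell of $v$.

c) The set $W\cup W'$ spans at most $2\delta|W|$ edges, and all vertices of $W$ have equally many neighbors in $W'$. For $W=W'$ the set spans at most $\delta|W|$ edges, which gives the same bound.

d) By (b), a neighbor of $v$ in $D\cap Q$ has more than $2\delta$ neighbors in the color class of $v$. By (c), that class is larger than $Q$. Now apply (c) to $v$. ∎

**Paths and rays.** The next two lemmas turn the regularity of $\chi$ into induced subgraphs.

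Call disjoint paths *aligned* if they have the same number of vertices, their $i$-th vertices lie in a common color class for each $i$, and every edge of $G$ among their vertices joins positions differing by at most one. Let $X$ be the set of their first vertices and $Y$ the set of their last vertices.

**Lemma 2.6. (\*)** *There is a constant $\beta$, independent of $\tau$, such that the subgraph induced by any $s$ aligned paths contains at least $s/\beta$ pairwise non-touching $X$–$Y$ paths.*

Given disjoint sets $S,U\subseteq V$, define the *depth* of a vertex as its distance from $S$ in $G[S\cup U]$. A *ray* is a path $v_0v_1\dots v_j$ in this subgraph, with $j\ge1$, in which each $v_i$ has depth $i$. Its *source* is $v_0$ and its *body* is $\{v_1,\dots,v_j\}$. Put
$$b=(6\delta+1)h+2\delta .$$

**Lemma 2.7. (\*)** *The following holds if $\tau$ exceeds a suitable constant. Let $D$ be closed, and let $S,U$ be disjoint unions of cells of $\pi_D$ with $U\cap D=\emptyset$. Let $L$ be a ray and $Q$ a color class. Then at most $b$ vertices of $D\cap Q$ are sources of rays whose bodies touch the body of $L$.*

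**Decomposing by ranks.** The *rank* of a vertex $v$ is $|\operatorname{cl}(v)|$. It is constant on color classes. By Lemma 2.5(a), a vertex $u\in\operatorname{cl}(v)$ either has smaller rank than $v$ or has the same closure. The following theorem is our main structural result.

**Theorem 2.8. (\*)** *There is a constant $\tau\ge b$ such that, for every $G\in\mathcal S(h,t)$, every $r$, and every component $Z$ of the subgraph induced by the vertices of rank at least $r$:*

*a) all vertices of rank $r$ in $Z$ have the same closure;*

*b) $\operatorname{val}(z,y)\le b$ for all $z\in Z$ and $y\in N(Z)$.*

We fix this $\tau$ and call the components $Z$, over all $r$, the *pieces* of $G$. The *top* $\operatorname{Top}(Z)$ consists of the vertices of least rank in $Z$. The *children* of $Z$ are the components of $G[Z\setminus\operatorname{Top}(Z)]$, and they are again pieces. Every vertex $z$ lies in the top of exactly one piece, denoted by $Z_z$.

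The *bag* of $Z$ is $B(Z)=\operatorname{Top}(Z)\cup N(Z)$. It contains $N(C)$ for every child $C$ of $Z$. By Theorem 2.8 and Lemma 2.5(b),
$$B(Z_z)\subseteq\operatorname{cl}(z)\qquad\text{for every vertex } z. \tag{1}$$

## 3 Group-computing tools

We use the language of labeling cosets, as in [29]. A *labeling* of a finite set $X$ is a bijection $X\to\{1,\dots,|X|\}$. A *labeling coset* is a set $\Lambda=\Gamma\lambda$, where $\lambda$ is a labeling and $\Gamma$ is a group of permutations of the labels, given by generators. Maps are composed from right to left.

Put $d=\max(\tau,b!)$. Call $\Gamma$ and $\Lambda$ *tame* if every non-abelian composition factor of $\Gamma$ embeds in the symmetric group of degree $d$. Tame groups are closed under subgroups, quotients and extensions.

**Theorem 3.1 (Miller [21], extending Luks [19]).** *Fix $d$. Given a tame group $\Gamma$ and two hypergraphs with colored edges on its domain, one can compute in polynomial time the set of elements of $\Gamma$ that map the first hypergraph to the second. This set is empty or a coset.*

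A construction is *invariant* if every automorphism of $G$ carries its output for a vertex $z$ to its output for the image of $z$. We need invariance only within one run of the algorithm. We may therefore keep a global table, which numbers the groups and other data on label sets as they first appear.

**Operations on cosets.** Let $\Lambda=\Gamma\lambda$ be a tame labeling coset of $X$. The following operations take polynomial time, preserve invariance, and return tame cosets.

- **Stabilize** a colored hypergraph $\mathcal K$ on $X$. For each group $\Gamma$, the table holds one representative of each $\Gamma$-orbit of hypergraphs met so far. By Theorem 3.1, find the representative $\mathcal K_0$ of the orbit of $\lambda(\mathcal K)$, inserting it if it is new. Return $\{\lambda'\in\Lambda:\lambda'(\mathcal K)=\mathcal K_0\}$. We call $\mathcal K_0$ the *form* of $\mathcal K$.
- **Restrict** to $X'\subseteq X$. Stabilize $X'$ and return the orderings that the remaining labelings induce on $X'$.
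- **Name** a family $Y$ of distinct subsets of $X\times\{1,\dots,j\}$, where $j$ is polynomially bounded. Let $\Gamma$ act on the first coordinate and stabilize $Y$. Each remaining labeling orders $Y$ lexicographically. This gives a coset of $X\sqcup Y$.
- **Attach** disjoint new sets $X_x$, for $x\in X$, equipped with tame cosets $\Lambda_x=\Gamma_x\lambda_x$. First stabilize the coloring $x\mapsto(|X_x|,\Gamma_x)$. Then take all labelings that list $X$ by a remaining labeling, followed by the sets $X_x$ in the same order, each listed by a member of $\Lambda_x$. Their group is an extension of $\prod_x\Gamma_x$ by a tame group.

The next lemma is essentially due to Neuen [22].

**Lemma 3.2.** *One can compute, invariantly and in polynomial time, a tame labeling coset of $\operatorname{cl}(z)$ for every vertex $z$.*

*Proof.* We follow the computation of $\operatorname{cl}(z)$ and maintain a tame labeling coset of the set of current cells. Initially the cells are the classes of $\chi(z,\cdot)$, ordered by color. There are at most $2n$ steps, of two kinds.

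In a refinement step, a new cell is identified by its old cell and by the numbers $|\{w\in A:\chi(v,w)=c\}|$. Here $v$ is any of its vertices, $A$ ranges over the old cells, and $c$ over the colors. So we can *name* the new cells and *restrict* to them.

In the other kind of step, the cells of size at most $\tau$ are split into singletons. We *attach* to each such cell its singletons, with all their labelings, and *restrict* to the new cells.

At the end we restrict to the singleton cells. These are the vertices of $\operatorname{cl}(z)$. ∎

## 4 Main algorithm

We can now state the main result and two consequences.

**Theorem 4.1.** *For all fixed $h$ and $t$, there is a polynomial-time algorithm that, given graphs $G_1$ and $G_2$, either decides whether $G_1\simeq G_2$ or correctly reports that one of them is not in $\mathcal S(h,t)$. In particular, for every graph $F$, isomorphism is polynomial on $K_{t,t}$-free graphs with no induced subdivision of $F$.*

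**Corollary 4.2. (\*)** *Let $t\ge2$ and let $\mathcal H$ be any class of graphs. Isomorphism of $K_{t,t}$-free $\mathcal H$-graphs is polynomial if some graph is a minor of no member of $\mathcal H$. Otherwise it is GI-complete.*

**Corollary 4.3. (\*)** *Let $\mathcal G$ be defined by finitely many forbidden induced subgraphs, and suppose that all its members are $K_{t,t}$-free. Isomorphism on $\mathcal G$ is polynomial if $\mathcal G\subseteq\mathcal S(h,t)$ for some $h$. Otherwise it is GI-complete.*

Theorem 4.1 follows from a more detailed statement.

**Theorem 4.4.** *Suppose that $G$ satisfies (a) and (b) of Theorem 2.8. One can compute, invariantly and in polynomial time, a number $\operatorname{type}(z)$ and a labeling coset $\Lambda_z=\Gamma_z\lambda_z$ of $N(Z_z)$ for every vertex $z$, such that:*

*(T1) Every labeling in $\Lambda_z$ lists the vertices $y$ in non-decreasing order of $\chi(z,y)$. The labels thus split into intervals of length at most $b$, one for each color.*

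*(T2) The type of $z$ determines these intervals, the group $\Gamma_z$, and $|\operatorname{Top}(Z_z)|$.*

*(T3) If $\operatorname{type}(z)=\operatorname{type}(z')$, $\lambda\in\Lambda_z$ and $\lambda'\in\Lambda_{z'}$, then $\lambda'^{-1}\lambda$ extends to an isomorphism from $G[Z_z\cup N(Z_z)]$ to $G[Z_{z'}\cup N(Z_{z'})]$.*

*Proof.* We process the vertices in order of decreasing rank. Fix $z$ and put $Z=Z_z$. An *item* is a vertex in the top of a child of $Z$. All items have already been processed.

1. By Lemma 3.2 and (1), obtain a tame coset of the bag $B(Z)$.

2. Organize the cosets of the items into a forest of bounded branching, as follows.

   Let $u$ be an item, and let $\Sigma_1,\dots,\Sigma_p$ be the symmetric groups on its intervals. By (T1), $\Gamma_u\le\Sigma_1\times\dots\times\Sigma_p$. Each $\Sigma_i$ is normal in this product, so the sets
   $$\Gamma_u^i=\Gamma_u\Sigma_1\cdots\Sigma_i\qquad(0\le i\le p)$$
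   form a tower of groups with consecutive indices at most $b!$.

   The nodes of the forest are the distinct triples $(\operatorname{type}(u),i,\Gamma_u^i\Lambda_u)$. For $i<p$, the parent of such a node is $(\operatorname{type}(u),i+1,\Gamma_u^{i+1}\Lambda_u)$. By (T2) this is well defined, and every node has at most $b!$ children.

   A root is determined by a type and an ordered partition of a nonempty subset of $B(Z)$. Hence we can *name* the roots. We then *attach* the other nodes level by level, allowing all labelings of the children of each node.

3. To every leaf $(\operatorname{type}(u),0,\Lambda_u)$, *attach* a private copy of $N(Z_u)$ with the coset $\Lambda_u$. This coset is tame by (T1).

4. *Stabilize* the colored hypergraph that records:
   - the graph $G[B(Z)]$, the set $N(Z)$, and the colors $\chi(z,\cdot)$ on $N(Z)$;
   - for each leaf, its type and the number of items that give this leaf;
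   - for each copied vertex, an edge to its leaf and an edge of another color to its original.

5. Order $N(Z)$ by $\chi(z,\cdot)$, breaking ties by a labeling from Step 4. The resulting orderings form a coset, which we call $\Lambda_z$. Let $\operatorname{type}(z)$ be the table number of the form from Step 4 together with the data in (T2).

All steps are invariant, and all sets have polynomial size. Property (T2) holds by construction, and (T1) follows from Theorem 2.8(b). It remains to prove (T3), which we may assume for all items.

Let $z$ and $z'$ have the same type, and put $Z'=Z_{z'}$. Given $\lambda$ and $\lambda'$, choose labelings from Step 4 that induce them. Let $\varphi$ be the bijection matching elements with equal labels. The forms are equal, so $\varphi$ is an isomorphism of the two hypergraphs. In particular, it induces an isomorphism $G[B(Z)]\to G[B(Z')]$ that extends $\lambda'^{-1}\lambda$.

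Moreover, $\varphi$ maps each leaf to a leaf of the same type and multiplicity. Let $u$ and $u'$ be items giving two such leaves. By Step 3, the labelings order the attached copies by members of $\Lambda_u$ and $\Lambda_{u'}$. The edges to the originals then show that $\varphi$ acts on $N(Z_u)$ as $\nu'^{-1}\nu$, for some $\nu\in\Lambda_u$ and $\nu'\in\Lambda_{u'}$. By (T3) for items, this map extends from $Z_u$ to $Z_{u'}$.

Identify the two bags along $\varphi$. Call two children *equivalent* if their tops have equal size, they have the same neighborhood, and they are isomorphic by a map fixing that neighborhood pointwise. We have just obtained a bijection between the items of $Z$ and those of $Z'$ under which matched items lie in equivalent children.

Within an equivalence class, all children contain the same number of items. Each class therefore contains equally many children of $Z$ and of $Z'$. Distinct children do not touch, so we can extend $\varphi$ to them independently. This proves (T3). ∎

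*Proof of Theorem 4.1.* By comparing components, we may assume that $G_1$ and $G_2$ are connected. Run Procedure 2.4 on their disjoint union $G$. If (a) or (b) of Theorem 2.8 fails, then $G\notin\mathcal S(h,t)$, and so one of the inputs is not in $\mathcal S(h,t)$.

Otherwise apply Theorem 4.4. Both $V(G_1)$ and $V(G_2)$ are pieces with empty neighborhoods. If their tops contain vertices of a common type, then $G_1\simeq G_2$ by (T3). Conversely, an isomorphism gives an automorphism of $G$ exchanging the two pieces, and this automorphism preserves types. ∎

## 5 Conclusions

We have extended polynomial-time isomorphism testing from excluded subdivisions to excluded induced subdivisions in $K_{t,t}$-free graphs. A hereditary $K_{t,t}$-free class not covered by Theorem 4.1 contains a proper subdivision of every graph.

The exponent of our running time depends on $h$ and $t$ through Theorem 3.1, so we do not obtain fixed-parameter tractability. Our theorem also does not contain the results on $T$-graphs [1, 3], since those graphs may have large cliques. It would be interesting to find a natural tractable family containing both. The GI-completeness results in [2, 18] limit what such a family could be.

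## Appendix A Additions to Section 2

### Proof of Lemma 2.6

By Theorem 2.2, it suffices to bound the maximum degree of the subgraph induced by the paths. Let $w$ be a vertex at some position, and let $W$ be its color class. By Lemma 2.5(c), it has at most $2\delta$ neighbors at the same position.

Consider an adjacent position, with color class $W'$. If $|W|\ge|W'|$, then $w$ has at most $2\delta$ neighbors there. Otherwise $W\ne W'$, and each vertex of $W'$ has at most $2\delta$ neighbors in $W$.

In the latter case, let $F$ be the graph on $W$ in which two vertices are adjacent if they have a common neighbor in $W'$. It is regular, by coherence. Assign to each edge of $F$ one such common neighbor. A vertex of $W'$ is assigned to at most $2\delta^2$ edges, so at least $|E(F)|/(2\delta^2)$ edges have pairwise distinct assigned vertices. Theorem 2.1 gives $|E(F)|\le2\delta^3|W|$, so $F$ has degree at most $4\delta^3$.

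Every neighbor of $w$ at the adjacent position lies on the path through $w$ or on the path through an $F$-neighbor of $w$. There are therefore at most $4\delta^3+1$ such neighbors. ∎

### Disjoint trees

We need a version of the disjoint-trees lemma of Grohe, Neuen and Wiebking [14], and include a proof. Call two cells *adjacent* if an edge of $G$ joins them. A *copy* of a tree $T$ of cells consists of one vertex from each cell of $T$, with vertices adjacent whenever their cells are adjacent in $T$.

**Lemma A.1.** *Let $D$ be closed. Let $T$ be a tree with at most $h$ leaves, formed by distinct cells of $\pi_D$ outside $D$ and by adjacencies between them. If $\tau\ge3hs$, then $T$ has $s$ disjoint copies.*

*Proof.* Suppose that we have $j<s$ disjoint copies, with vertex set $J$. We find $j+1$.

Root $T$ at a leaf. Call its leaves and branching nodes *key nodes*. They divide $T$ into at most $2h$ paths. For a key node $W$, call $v\in W\setminus J$ *good* if the subtree rooted at $W$ has $j+1$ disjoint copies whose vertices in $W$ are $(J\cap W)\cup\{v\}$. Let $\varepsilon(W)$ be the fraction of vertices of $W$ that are not good. For a leaf other than the root, $\varepsilon(W)\le j/\tau$.

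Let $W'$ be a key node directly below $W$. Consider the edges between consecutive cells on the path from $W$ to $W'$, directed downwards. Call $v\in W\setminus J$ *extendable* if there are $j+1$ disjoint directed paths from $(J\cap W)\cup\{v\}$ to $(J\cap W')\cup\{v'\}$ for some good $v'\in W'$. Let $X$ consist of $J\cap W$ and the non-extendable vertices. Let $X'$ consist of $J\cap W'$ and the good vertices of $W'$.

There are no $j+1$ disjoint directed $X$–$X'$ paths. Otherwise an augmenting path would enlarge the existing $j$ paths while keeping their ends, and would make a vertex of $X\setminus J$ extendable. By Menger's theorem, at most $j$ vertices separate $X$ from $X'$.

Start at a uniformly random vertex of $W$ and take uniformly random steps down to $W'$. By biregularity, the walk is uniformly distributed in every cell. It hits the separator with probability at most $j/\tau$. Hence
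$$|X|/|W|\le\varepsilon(W')+j/\tau .$$

A vertex of $W$ that is extendable towards every key node directly below $W$ is good. Summing over the tree, the root satisfies $\varepsilon\le3hj/\tau<1$. It therefore contains a good vertex. ∎

### Proof of Lemma 2.7

Depth is constant on cells, because $S$ and $U$ are unions of cells of a stable partition. Suppose that there are more than $b$ such sources. For each of them, $y$, choose a ray $L_y$ whose body touches the body of $L$. End $L_y$ at the first vertex of its body that does so, and let $u_y$ be its vertex of depth $1$.

**Choosing branch vertices.** Discard the sources adjacent to the depth-$1$ vertex of $L$. By Lemma 2.5(d), at most $2\delta$ are discarded. On the remaining sources, draw an arc from $y$ to $y'\neq y$ if $y'$ is a neighbor of $u_y$ or an out-neighbor of $y$. All out-degrees are at most $3\delta$, so there are $h$ sources $y_1,\dots,y_h$ with no arcs between them.

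Write $u_i=u_{y_i}$. Let $I$ be the union of the bodies of $L,L_{y_1},\dots,L_{y_h}$, with $u_1,\dots,u_h$ removed. Then:

- $I$ is connected, and every $u_i$ has a neighbor in $I$;
- the $y_i$ are pairwise non-adjacent and have no neighbors in $I$;
- $y_i$ is adjacent to $u_j$ only if $i=j$.

Each $y_i$ is a singleton cell, so adjacency to $y_i$ depends only on the cell. In particular, the cells of $u_1,\dots,u_h$ are distinct and do not meet $I$. Call them *terminals*.

**A tree of cells.** The terminals and the cells meeting $I$ include at most $h+1$ cells of each depth. Their adjacency graph therefore has maximum degree at most $3(h+1)$.

Start with a cell that meets $I$ and is adjacent to the first terminal. For each further terminal, add a shortest path of cells meeting $I$ from a neighbor of that terminal to the current tree. Finally, attach each terminal to the cell where its path starts. We obtain a tree $T$ whose leaves are the terminals.

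The new cells of each added path form an induced path, and only the last of them has neighbors in the earlier tree. Hence the adjacency graph on all cells of $T$ consists of at most $2h$ disjoint induced paths and at most $6h(h+1)$ further edges. Call the ends of these paths and edges *joints*. There are at most $\kappa=4h+12h(h+1)$ joints.

The other cells form at most $\kappa$ induced paths, which we call *stretches*. Distinct stretches are non-adjacent, and only the end cells of a stretch are adjacent to joints.

**Making the copies non-touching.** Assume $\tau\ge3hs$, where
$$s=\tbinom h2(6\kappa\delta+1)\beta^\kappa .$$
Take $s$ disjoint copies of $T$ by Lemma A.1.

We treat the stretches one at a time. Within a stretch, the current trees form aligned paths. Replace these by the non-touching paths of Lemma 2.6. A new path begins on one old tree and ends on a possibly different one. Join it to the part of the first tree before the stretch and to the part of the second tree after the stretch. Discard all unused parts.

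This leaves disjoint trees, and their number drops by a factor of at most $\beta$. Every tree still has exactly one vertex in each joint and in each end cell of a stretch. Its terminal vertices are still leaves.

After all stretches have been treated, an edge between different trees can only join vertices in joints or in end cells of stretches. Each tree has at most $3\kappa$ such vertices. Any $j$ trees are therefore joined by at most $3\kappa\delta j$ edges. It follows that a fraction $1/(6\kappa\delta+1)$ of the trees are pairwise non-touching, and so we have $\binom h2$ such trees.

Assign one of them to each pair $\{i,j\}$. Take the path in that tree between its $i$-th and $j$-th terminal vertices, and shorten it to an induced path. These paths, together with $y_1,\dots,y_h$, form an induced proper subdivision of $K_h$. This is a contradiction. ∎

### Proof of Theorem 2.8(a)

Define the constants
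$$\rho=12\delta+4b,\qquad \gamma=3^{-\rho-2},\qquad s=\lceil2\beta^2\mu/\gamma\rceil,\qquad \sigma=\lceil120\delta s/\gamma\rceil .$$
Choose $\tau\ge b\sigma^2$ large enough for Lemma 2.7.

We show that a counterexample yields a dense graph whose edges can be realized by non-touching paths of $G$. Neuen [23] uses an analogous strategy, with disjoint paths, for excluded topological subgraphs.

**Step 1: A shortest counterexample.** Let $S$ be the set of vertices of rank $r$, and let $U$ be the set of vertices of greater rank. Depth and rays refer to these sets. Depth is constant on color classes. For $x\in S$ we have $\operatorname{cl}(x)\cap U=\emptyset$, so Lemma 2.7 applies with $D=\operatorname{cl}(x)$.

If (a) fails, there is a path $x_0x_1\dots x_\ell$ with inner vertices in $U$ whose ends lie in $S$ and have different closures. Choose it with $\ell$ minimum. Neither end lies in the closure of the other, so Lemma 2.5(b,c) gives $\ell\ge2$. Minimality gives:

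> (S1) Two vertices of $S$ joined by a walk of length less than $\ell$ with inner vertices in $U$ have the same closure.

It follows that $x_i$ has depth $\min(i,\ell-i)$. Indeed, a closer vertex of $S$ would have the same closure as both $x_0$ and $x_\ell$.

Put $m=\lfloor(\ell-1)/2\rfloor$, and let $V_i$ be the color class of $x_i$. Since $2m<\ell$, (S1) and Lemma 2.7 give:

> (S2) For a vertex $w$ of depth between $1$ and $m$, each color class contains at most $b$ sources of rays ending in $w$.

Suppose that $m\ge1$. By Lemma 2.5(b), each vertex of $V_0$ has rays to more than $\tau$ vertices of $V_m$. Double counting, at both ends of the path, gives
$$|V_m|\ge\tau|V_0|/b,\qquad |V_{\ell-m}|\ge\tau|V_\ell|/b. \tag{2}$$
If $m=0$, then $\ell=2$, and Lemma 2.5(b,c) similarly gives $|V_1|\ge\tau|V_0|/(2\delta)\ge\sigma|V_0|$.

**Step 2: Lanes.** We distinguish two cases.

- *Case I:* $\ell$ is odd, or $|V_{m+1}|\ge\sigma|V_0|$. Put $k=\ell$.
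- *Case II:* $\ell$ is even and $|V_{m+1}|<\sigma|V_0|$. Then $m\ge1$. Put $k=m+1$.

A *lane* is a walk $w_0\dots w_k$ with $w_i\in V_i$ for all $i$ and $\chi(w_0,w_k)=\chi(x_0,x_k)$. Its two ends are distinct and non-adjacent. In Case I they have different closures.

A *hub* is a vertex of $V_0\cup V_k$. If $m\ge1$, each end of depth $0$ has an *arm*, formed by the next $m$ vertices of the lane. The last vertex of the arm is its *tip*. The *central* vertices of a lane are its inner vertices of depth at least $m$. There are at most three of them. Every inner vertex is central or lies on an arm.

The *territory* of a hub $x$ consists of $x$ and all vertices of depth less than $m$ on arms at $x$. A *rival* of a lane $L$ is a hub, other than the ends of $L$, that is an out-neighbor of an end of $L$ or whose territory touches an inner vertex of $L$.

Put $M=\min(|V_0|,|V_k|)$. We claim the following.

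> (L1) In a uniformly random lane, each $w_i$ is uniform in $V_i$. Conditioned on either end, the vertex at any other position takes any given value with probability at most $1/\sigma$.
>
> (L2) Every central vertex lies in a color class of size at least $\sigma M$.
>
> (L3) Every lane has at most $\rho$ rivals.

For (L1), coherence shows that the number of lanes with $w_0=x$ and $w_i=w$ depends only on $\chi(x,w)$. The same holds at the other end. This gives uniformity. If we condition on an end $x\in S$, all other vertices of the lane lie outside $\operatorname{cl}(x)$. Lemma 2.5(b) then bounds each probability by $1/\tau$.

It remains to condition on $w_k$ in Case II. Then $w_0$ is uniform among
$$\operatorname{val}(x_k,x_0)=\operatorname{val}(x_0,x_k)\,|V_0|/|V_k|>\tau/\sigma\ge b\sigma$$
vertices. By (S2), a given inner vertex is compatible with at most $b$ of them. This proves (L1).

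Claim (L2) follows from (2) and the definition of the cases.

For (L3), we count the rivals of a lane $L$.

- At most $2\delta$ are out-neighbors of its ends.
- A hub in $S$ can be adjacent only to inner vertices of depth $1$. There are at most two of these. By Lemma 2.5(b,c), each has at most $2\delta$ neighbors in each of $V_0$ and $V_k$ that lies in $S$. This gives at most $8\delta$ rivals.
- In Case II, a hub in $V_{m+1}$ can be adjacent only to the inner vertex $w_m$. By (2), $|V_m|\ge|V_{m+1}|$, so there are at most $2\delta$ such hubs.
- Suppose that a territory vertex of a hub $x'$, of depth between $1$ and $m-1$, touches an inner vertex of $L$. That inner vertex has depth at most $m$, so it lies on the arm at an end $x$ of $L$. By (S1), $x'\in\operatorname{cl}(x)$. Lemma 2.7, applied to at most two arms and two color classes, gives at most $4b$ such hubs.

The total is at most $\rho$.

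**Step 3: Clean lanes.** Put each hub independently into a set $A_0$, into a set $A_1$, or into neither, each with probability $1/3$. Call a lane *clean* if $w_0\in A_0$, $w_k\in A_1$, and none of its rivals lies in $A_0\cup A_1$.

By (L3), each lane is clean with probability at least $\gamma$. Fix $A_0$ and $A_1$ so that at least a fraction $\gamma$ of all lanes are clean. The ends of all clean lanes form an independent set. We also have:

> (C) If a vertex on the arm at $x$ of a clean lane touches the territory of a hub $x'\in(A_0\cup A_1)\cap S$, then $x'=x$.

Indeed, (S1) gives $\operatorname{cl}(x')=\operatorname{cl}(x)$, so $x'$ is not the other end of that lane. It is not a rival either.

For a hub $x$, let $G_x$ be the union of the arms at $x$ of all clean lanes, directed away from $x$. Since $A_0\cap A_1=\emptyset$, all these arms have the same sequence of color classes.

Call a set of tips *linked* at $x$ if it is the set of last vertices of disjoint directed paths in $G_x$ starting at depth $1$. The linked sets are the independent sets of a matroid, namely a gammoid [25]. The span of a linked set $R$ has rank $|R|$. By Menger's theorem, some $|R|$ vertices meet every directed path from depth $1$ to this span. Hence:

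> (M) For each linked set $R$ at $x$, there is a set of $|R|$ vertices such that every clean arm at $x$ avoiding it has a tip $e\notin R$ with $R\cup\{e\}$ linked.

**Step 4: Selecting lanes.** Choose the end position, $0$ or $k$, whose color class is larger, breaking a tie arbitrarily. The other end position has a class of size $M$.

Draw $M$ independent *batches* of lanes. For each batch, choose a uniformly random *center* $x$ in the larger class. Then draw $s$ independent uniformly random lanes having $x$ at the chosen position. By (L1), each drawn lane is uniform among all lanes.

Go through the $sM$ lanes batch by batch. *Accept* a lane $L$ if:

1. $L$ is clean;
2. no earlier lane has the same center and the same other end;
3. no central vertex of $L$ touches a central vertex of an earlier lane;
4. at each end of $L$ with an arm, its tip enlarges the linked set of tips of the previously accepted lanes at that end.

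Fix a drawn lane $L$, with center $x$ and other end $y$. The expected number of earlier lanes with center $x$ is at most $2s$: fewer than $s$ come from its own batch, and at most $s$ in expectation from earlier batches. The expected number of lanes from earlier batches with other end $y$ is at most $s$.

Given $x$ and all earlier lanes, $L$ is uniform among the lanes with center $x$. By (L1), Condition 2 fails with probability at most $2s/\sigma$. By (L1) and (M), the probability that $L$ is clean but Condition 4 fails at $x$ is also at most $2s/\sigma$.

If Condition 2 holds, the previously accepted lanes at $y$ all come from earlier batches. Given those batches and $y$, the lane $L$ is uniform among the lanes with that end. So the probability that Conditions 1 and 2 hold but Condition 4 fails at $y$ is at most $s/\sigma$.

For Condition 3, consider two independent random vertices, each taking any given value with probability at most $\varepsilon$. They touch with probability at most $(2\delta+1)\varepsilon\le3\delta\varepsilon$, since they must be equal or one must be an out-neighbor of the other. Two lanes give at most nine pairs of central vertices.

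Lanes in the same batch are independent given the center, and (L1) allows $\varepsilon=1/\sigma$. Lanes in different batches are independent, and (L1) and (L2) allow $\varepsilon=1/(\sigma M)$. Thus Condition 3 fails with probability at most
$$27\delta\left(\frac s\sigma+\frac{sM}{\sigma M}\right)=\frac{54\delta s}{\sigma}.$$

Altogether, $L$ is accepted with probability at least $\gamma-59\delta s/\sigma\ge\gamma/2$. Fix an outcome with at least $\gamma sM/2$ accepted lanes. They have at most $2M$ distinct ends, and no two have the same pair of ends.

**Step 5: Separating the arms.** Consider a hub $x\in A_0$ that has arms. The tips of the accepted lanes at $x$ are linked, and the linking paths are aligned. Lemma 2.6 gives pairwise non-touching paths from depth $1$ to at least a fraction $1/\beta$ of these tips. Use them as the *new arms* of the corresponding lanes, and discard the other lanes at $x$.

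Then do the same at every hub of $A_1$ that has arms. This is possible because subsets of linked sets are linked. At least $\gamma sM/(2\beta^2)\ge\mu M$ lanes remain.

For a remaining lane $L$, let $I_L$ consist of its central vertices and its new arms. This set is connected and contains a neighbor of each end of $L$. We claim that $I_L$ touches no other set $I_{L'}$, and no end of a remaining lane except the ends of $L$.

Central vertices of different lanes do not touch, by Condition 3. A central vertex of $L$ is not adjacent to an end of a remaining lane other than the ends of $L$, because $L$ is clean.

Every other possible contact involves a non-central vertex $v$ of a new arm, say at a hub $x$. This vertex has depth less than $m$. It lies in the territory of $x$ and on the arm at $x$ of some clean lane.

- If $v$ touches an end $x'$ of a remaining lane, then $x'$ has depth at most $m$, so $x'\in S$. By (C), $x'=x$.
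- If $v$ touches a vertex of another set $I_{L'}$, that vertex has depth at most $m$. It therefore lies on a new arm at some hub $x'$, and on the arm at $x'$ of a clean lane. By (C), $x'=x$. But distinct new arms at $x$ do not touch.

This proves the claim.

**Step 6: The subdivision.** Regard the remaining lanes as edges between their ends. They form a simple graph with at most $2M$ vertices and at least $\mu M$ edges. By Theorem 2.3, it contains a subdivision of $K_h$.

Replace every edge $L$ of this subdivision by an induced path of $G$ between the ends of $L$, with inner vertices in $I_L$. The ends form an independent set, so each such path has an inner vertex. By the claim in Step 5, the result is an induced proper subdivision of $K_h$ in $G$. This contradiction proves (a). ∎

### Proof of Theorem 2.8(b)

Let $U$ now be the set of vertices of rank at least $r$, and put
$$S=\{y':\chi(z,y')=\chi(z,y)\}.$$
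The vertices of $S$ lie in one color class and have a common rank less than $r$. By coherence, each of them is joined to $z$ by a path whose other vertices lie in $U$. The least length of such a path is the same for all of them.

In particular, $S\subseteq N(Z)$. By (a), all vertices of $S$ have the same closure $D$. This closure contains $S$ and, by the ranks, is disjoint from $U$.

The shortest paths just described are rays with respect to $S$ and $U$, and all their bodies contain $z$. Lemma 2.7 gives $\operatorname{val}(z,y)=|S|\le b$. ∎

## Appendix B Additions to Section 4

For every fixed $j\ge1$, the $j$-subdivisions of all graphs form a GI-complete class. Indeed, adding three universal vertices reduces the general problem to graphs of minimum degree at least three. Two such graphs are isomorphic exactly when their $j$-subdivisions are.

### Proof of Corollary 4.2

Suppose that no member of $\mathcal H$ has a $K_h$ minor, where $h\ge4$. Consider a representation of a proper subdivision of $K_h$ in a subdivision of some $H\in\mathcal H$.

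The subgraphs representing the $h$ branch vertices are pairwise disjoint. For each pair of branch vertices, the subgraphs representing the inner vertices of their path contain a connection between the two. These connections are pairwise disjoint and avoid the subgraphs of the other branch vertices. This gives a $K_h$ minor in the subdivision of $H$, and hence in $H$, a contradiction.

Since $\mathcal H$-graphs are closed under induced subgraphs, all $K_{t,t}$-free $\mathcal H$-graphs lie in $\mathcal S(h,t)$. Theorem 4.1 applies.

Otherwise, every graph $F$ is a minor of some $H\in\mathcal H$. For each edge of $F$, choose an edge of $H$ joining the corresponding branch sets, and subdivide it twice. Add each new vertex to the branch set next to it. The enlarged branch sets and the pairs of new vertices represent the $1$-subdivision of $F$. This graph is $K_{2,2}$-free, so the class is GI-complete. ∎

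### Proof of Corollary 4.3

If $\mathcal G\subseteq\mathcal S(h,t)$ for some $h$, apply Theorem 4.1. Otherwise, since $\mathcal G$ is hereditary, it contains a proper subdivision of every complete graph.

Let $q$ bound the orders of the forbidden graphs. Color each edge of a subdivided complete graph by the minimum of $q$ and its number of subdivision vertices. By Ramsey's theorem, there is $j\le q$ such that $\mathcal G$ contains subdivisions of arbitrarily large complete graphs in which all edges have color $j$.

If $j<q$, then $\mathcal G$ contains the $j$-subdivision of every graph, by heredity.

If $j=q$, consider an induced subgraph on at most $q$ vertices of the $q$-subdivision of any graph. Each of its components contains at most one original vertex, and is therefore a path or a subdivided star. Such a forest is an induced subgraph of every subdivision of a sufficiently large complete graph in which each edge is subdivided at least $q$ times. So it belongs to $\mathcal G$ and is not forbidden. Hence $\mathcal G$ contains the $q$-subdivision of every graph.

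In both cases $\mathcal G$ is GI-complete. ∎
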